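\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\veps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Epstein zeta functions without real zeros]
{Universality of Epstein zeta functions and lattices without real zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every sufficiently large dimension has a lattice whose Epstein zeta
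function does not vanish on the positive real axis. This answers a question of
Sarnak and Str\"ombergsson.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Real zeros of Epstein zeta functions}

Let $X_n$ be the space of lattices of covolume $1$ in $\RR^n$ and let $\mu_n$ be
its $\mathrm{SL}_n(\RR)$-invariant probability measure. The Epstein zeta function
of $L\in X_n$ is the general Dirichlet series
$$E_n(L,s)=\sum_{x\in L\setminus\{0\}}|x|^{-2s},\qquad \Re s>n/2.$$
It extends meromorphically to the plane, with a simple pole at $n/2$, and
$\pi^{-s}\Gamma(s)E_n(L,s)$ is unchanged when $(L,s)$ is replaced by
$(L^*,n/2-s)$, where $L^*$ is the dual lattice. It is positive on $(n/2,+\infty)$
and negative near both ends of $(0,n/2)$.

For $0<s<n/2$, the mean value of $E_n(\cdot,s)$ on $X_n$ is zero. Hence a lattice
minimizing $E_n(\cdot,s)$ for every $s>0$ has no real zero in that interval. This
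observation led Sarnak and Str\"ombergsson \cite{SaSt} to the following problem
(see also \cite{So13}).
\begin{quote}
Are there arbitrarily large $n$ for which some $L\in X_n$ is such that
$E_n(L,\cdot)$ has no zero in $(0,+\infty)$?
\end{quote}

Such lattices exist in some small dimensions, for instance $E_8$ and the Leech
lattice, which are universally optimal \cite{CKMRV}. In large dimension, the
closest result that we know is due to S\"odergren \cite{So13}. For fixed $c>1/4$,
he found the limit law of the normalized function on $[cn,n/2)$, and showed that
it is negative there with a limiting probability strictly between $0$ and $1$.
This does not reach the central point $n/4$, near which a typical lattice does
have real zeros. We answer the question in every large dimension.

\begin{theorem}\label{thm:main}
There exist $n_0$ and $C>0$ such that, for all $n\geq n_0$,
$$\mu_n\big(\{L\in X_n:\ E_n(L,s)<0\textrm{ for all }s\in(0,n/2)\}\big)
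\geq\exp(-Cn^{1/5}).$$
\end{theorem}

The proof is probabilistic, and we have not computed $n_0$.

\subsection{Universality with respect to the lattice}

Let $v_n$ be the volume of the unit ball and let $V(x)=v_n|x|^n$. We set
$$Z(L,\sigma)=v_n^{-\sigma}E_n(L,n\sigma/2).$$
This is the continuation of $\sum_{x\neq0}V(x)^{-\sigma}$. It has a pole of
residue $1$ at $\sigma=1$, and its central point is $\sigma=1/2$. Andersson and
S\"odergren \cite{AS} proved that $Z$ is universal in the lattice variable, as
$n\to+\infty$, on compact subsets of the open strip $1/2<\Re\sigma<1$. Theorem
\ref{thm:main} is a special case of a universality statement which covers the
whole critical segment, for $L$ and $L^*$ at once.

\begin{theorem}\label{thm:universal}
Let $F,F^*:[1/2,1]\to\RR$ be continuous and let $\delta\in(0,1/2)$. There exists
$C>0$ such that, for all large $n$, the lattices $L\in X_n$ with the following
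properties form a set of measure at least $\exp(-Cn^{1/5})$:
\begin{enumerate}[(i)]
\item $Z(L,\sigma)+\frac1{1-\sigma}<F(\sigma)+\delta$ for all $\sigma\in[1/2,1)$;
\item $Z(L,\sigma)+\frac1{1-\sigma}>F(\sigma)-\delta$ for all
$\sigma\in[1/2+\delta,1)$;
\item the same inequalities hold with $(L^*,F^*)$ in place of $(L,F)$.
\end{enumerate}
\end{theorem}

One cannot ask for (ii) down to $1/2$, because $Z(L,1/2)=Z(L^*,1/2)$. The theorem
also allows us to place the real zeros at will.

\begin{corollary}\label{cor:zeros}
Let $A$ be a compact subset of $[0,1]$ and let $\delta>0$. For all large $n$ there
is $L\in X_n$ such that every zero of $Z(L,\cdot)$ in $(0,1)$ is within $\delta$
of $A$, and every point of $A$ is within $\delta$ of such a zero.
\end{corollary}

To reach the target $F$ we use the idea behind Bayart's universality theorems for general
Dirichlet series \cite{Bay}, which builds on Bagchi's method \cite{Bag}. Suppose
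that every short window of frequencies carries nearly the largest possible mass of
coefficients. Then no nonzero Laplace transform is summable against these
coefficients, so that by duality the series can be moved to any target. Meanwhile
its random fluctuations are governed by the sum of the squares, which is much
smaller.

In our situation the window $\log V\in[u,u+1]$ contains about $e^u$ lattice
vectors, and this number fluctuates by about $e^{u/2}$. Where \cite{Bay} rotates
coefficients, we modify the density of the vectors in each
window. This is done twice. Finitely many windows produce the target $F$, through
the duality argument (Lemma \ref{lem:density}). Then about $n^{4/5}$ windows are
slightly thinned, in order to overcome the fluctuations near $\sigma=1/2$, which
have size $\sqrt n$.

The second operation is a large deviation, out of reach of a limit theorem. The
volumes of the short vectors of a random lattice are known to be asymptotically
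Poisson \cite{So11}, jointly with those of the dual lattice \cite{SS22}. A growing
number of short vectors is treated in \cite{Kim}, and moments of fixed order for
exponentially large balls in \cite{SS19}. We need all these features together,
with an exponentially small error. This is Proposition \ref{prop:moments}, the main
new tool. We then change the measure by the square of a polynomial, as in the
resonance method \cite{Sou}, the polynomial being a truncated exponential as in
\cite{RS}.

\subsection{Organisation of the paper}

Section \ref{sec:useful} collects the tools. Section \ref{sec:moments} compares a
lattice and its dual with two Poisson processes, and Section \ref{sec:measure}
constructs the new measure. Theorem \ref{thm:universal} is proved in Section
\ref{sec:proof}. Theorem \ref{thm:main} and Corollary \ref{cor:zeros} are deduced
in Section \ref{sec:applications}.

\section{Useful results}\label{sec:useful}

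From now on $n$ is large, $\nu=n/2$ and $U=n^{4/5}$. The letters $c,C$ denote
positive absolute constants. A function $f$ on $(0,+\infty)$ is identified with the
radial function $f\circ V$ on $\RR^n$, which has the same $L^p$-norms. We write
$\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$ and
$$S_L(f)=\sum_{x\in L\setminus\{0\}}f(x)-\int_{\RR^n}f.$$
Recall that $L\mapsto L^*$ preserves $\mu_n$.

If $M$ is a free $\ZZ$-module of rank $m$, any basis identifies
$[M]:=M\otimes\RR^n$ with $(\RR^n)^m$, and we endow $[M]$ with the resulting
Lebesgue measure. Passing to a submodule of index $\kappa$ multiplies this measure
by $\kappa^{-n}$. A linear form on $M$ induces a map $[M]\to\RR^n$. For a subspace
$A$ of $\QQ^I$ we put $[A]=[A\cap\ZZ^I]\subset(\RR^n)^I$. We shall use Rogers' mean
value formula \cite{Ro,Sch} in the following form.

\begin{lemma}\label{lem:rogers}
Let $K<n$ and let $f_1,\dots,f_K$ be nonnegative Borel functions on $\RR^n$. Then
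$$\int_{X_n}\prod_{i=1}^K\Big(\sum_{x\in L}f_i(x)\Big)d\mu_n(L)
=\sum_{A}\int_{[A]}\prod_{i=1}^Kf_i(x_i)\,dx,$$
where $A$ runs over all subspaces of $\QQ^K$, including $\{0\}$.
\end{lemma}

Let $d=d(A)$ be the largest absolute value of a maximal minor of a basis of
$A\cap\ZZ^K$, and fix a set of indices $I(A)$ on which it is attained. The $x_i$,
$i\in I(A)$, are coordinates on $[A]$, in which the measure is
$d^{-n}\prod dx_i$. By Cramer's rule, the other $x_i$ are linear combinations of
them with coefficients $a/d$, where $a\in\ZZ$ and $|a|\leq d$. Thus at most
$2^K(2d+1)^{K^2}$ subspaces have $d(A)=d$. When $K^2+1<n$, it follows that the
formula holds, with absolute convergence, for all bounded integrable $f_i$.

Let $(\mathbf e_i)$ be the canonical basis. An index $i$ is a \emph{loop} of $A$ if
$\mathbf e_i\perp A$, and a \emph{coloop} if $\mathbf e_i\in A$. A loop contributes
a factor $f_i(0)$ to the integral and a coloop contributes a factor $\int f_i$.
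Hence, by inclusion and exclusion,
\begin{equation}\label{eq:centred}
\int_{X_n}\prod_{i=1}^KS_L(f_i)\,d\mu_n
=\sum_{A\textrm{ without loops or coloops}}\int_{[A]}\prod_{i=1}^Kf_i(x_i)\,dx.
\end{equation}
For $K=2$ and $f$ real, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:variance}
\int_{X_n}S_L(f)^2d\mu_n\leq2\zeta(n/2)^2\|f\|_2^2\leq3\|f\|_2^2.
\end{equation}

Our exponential savings come from the sharp Hausdorff--Young inequality of Babenko
and Beckner \cite{Be}.

\begin{lemma}\label{lem:beckner}
If $1<p\leq2$ and $1/p+1/q=1$, then
$\|\hat f\|_q\leq(p^{1/p}q^{-1/q})^{n/2}\|f\|_p$ for all $f\in L^p(\RR^n)$.
\end{lemma}

Let $\cF(u)$ be the set of real radial Borel functions such that
$|f|\leq\min(1,V^{-1/2})\one_{V\leq e^u}$. They satisfy $\|f\|_1\leq2e^{u/2}$,
$\|f\|_{4/3}\leq3e^{u/4}$ and $\|f\|_2^2\leq1+u$. For $q=4$ the constant in Lemma
\ref{lem:beckner} is at most $e^{-0.065n}$. Therefore
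\begin{equation}\label{eq:L4}
\|\hat f\|_2\leq\sqrt n\quad\textrm{and}\quad\|\hat f\|_4\leq e^{-n/70}
\qquad\textrm{for }f\in\cF(n/5).
\end{equation}
Moreover $p^{q/p}=(1+\frac1{q-1})^{q-1}\leq e$, so that for every integer $q\geq2$,
\begin{equation}\label{eq:Lq}
\prod_{i=1}^q\|\hat f_i\|_q\leq(e/q)^{n/2}e^{qU}
\qquad\textrm{for }f_1,\dots,f_q\in\cF(U).
\end{equation}

We next express $Z$ through $S_L$ and $S_{L^*}$. We always write
$\sigma=1/2+\veps$ with $0\leq\veps\leq1/2$. Put
$r=\pi|x|^2=(\Gamma(\nu+1)V)^{1/\nu}$,
$\gamma(\sigma)=\Gamma(\nu+1)^\sigma/\Gamma(\nu\sigma)$ and
$$h_\sigma=\gamma(\sigma)\int_1^{+\infty}e^{-rt}t^{\nu\sigma-1}dt,\qquad
h^*_\sigma=\gamma(\sigma)\int_1^{+\infty}e^{-rt}t^{\nu(1-\sigma)-1}dt.$$
Finally, let $w_\sigma=V^{-\sigma}-h_\sigma$.

\begin{lemma}\label{lem:weights}
The following hold.
\begin{enumerate}[a)]
\item $Z(L,\sigma)=S_L(h_\sigma)+S_{L^*}(h^*_\sigma)$ for $1/2\leq\sigma<1$.
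\item For all $V>0$, both $w_\sigma$ and $h_\sigma^*$ lie between $0$ and
$e^{-n\veps/7}V^{-1/2}$. For $1\leq V\leq e^{n/5}$,
$|\partial_\sigma w_\sigma|+|\partial_\sigma h^*_\sigma|
\leq Cne^{-n\veps/7}V^{-1/2}$.
\item For $V\leq e^U$, $w_\sigma\leq e^{-cn}V^{-1/2}$.
\item The restrictions to $V>e^{n/5}$ of $h_\sigma$, $h^*_\sigma$,
$\partial_\sigma h_\sigma$ and $\partial_\sigma h^*_\sigma$ have $L^2$-norm at most
$e^{-cn}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_L(t)=\sum_{x\in L\setminus\{0\}}e^{-\pi t|x|^2}$. Riemann's formula
reads
$$\pi^{-s}\Gamma(s)E_n(L,s)=\int_1^{+\infty}
\big(\theta_L(t)t^{s}+\theta_{L^*}(t)t^{\nu-s}\big)\frac{dt}t
-\frac1s-\frac1{\nu-s}.$$
Since $\int e^{-\pi t|x|^2}dx=t^{-\nu}$, the two polar terms are the integrals
subtracted in $S_{L^*}$ and $S_L$. Taking $s=\nu\sigma$ and multiplying by
$\gamma(\sigma)$ gives a).

For the rest we use the identity, valid for $a>-\nu\sigma$,
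\begin{equation}\label{eq:gamma}
\gamma(\sigma)\int_0^{+\infty}e^{-rt}t^{\nu\sigma+a-1}dt
=V^{-\sigma}\frac{\Gamma(\nu\sigma+a)}{\Gamma(\nu\sigma)r^a}.
\end{equation}
With $a=0$ it shows that $w_\sigma=\gamma(\sigma)\int_0^1e^{-rt}t^{\nu\sigma-1}dt$.
By Stirling's formula, $(\log\gamma)'(\sigma)=-\nu\log(e\sigma)+O(\log n)$, which
lies in $[-n,-n/7]$. Hence $\gamma(\sigma)\leq e^{-n\veps/7}\gamma(1/2)$. In the
integrals defining $w_\sigma$ and $h^*_\sigma$, the power of $t$ is at most
$t^{\nu/2-1}$. This gives the first part of b). Differentiation brings in a factor
at most $n+\nu|\log t|\leq n(t+t^{-1})$. Since $r\asymp\nu$ for
$1\leq V\leq e^{n/5}$, the second part follows from \eqref{eq:gamma} with
$\sigma=1/2$ and $a=\pm1$.

For c), we apply \eqref{eq:gamma} with $\sigma=1/2$ and $a=-\nu/10$. Here
$r\leq0.37\nu$, so that
$w_\sigma\leq w_{1/2}\leq V^{-1/2}\big(0.37\nu/(0.4\nu-1)\big)^{\nu/10}$.

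For d), note that $1+\log t\leq t^a$ when $t\geq1$ and $a\geq1$. So for every
$a\geq1$ the four functions are bounded by $nV^{-\sigma}((\nu\sigma+a)/r)^a$, where
$r\geq\nu V^{1/\nu}/e$. If $\sigma\geq0.52$, we take $a=1$ and get $CnV^{-0.52}$.
Otherwise we take $a=0.02\nu$. Since $(0.54e)^\nu\leq V^{0.96}$ for $V>e^{n/5}$, we
get $nV^{-1/2}((0.54e)^\nu/V)^{0.02}\leq nV^{-0.5008}$. Both bounds imply d).
\end{proof}

The last lemma is the duality argument of \cite[Sections 3 and 5]{Bay}, for
densities instead of unimodular coefficients. On a real segment it even reaches the
abscissa of absolute convergence.

\begin{lemma}\label{lem:density}
Let $V_0\geq1$. The functions $\sigma\mapsto\int_{V_0}^{+\infty}b(V)V^{-\sigma}dV$,
where $b$ is real, measurable, of bounded support and $|b|\leq1/2$, are dense in
$\mathcal C([1/2,1],\RR)$.
\end{lemma}

\begin{proof}
They form a convex set. If it is not dense, the Hahn--Banach theorem gives a
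nonzero real measure $m$ on $[1/2,1]$ which is bounded above on it. Let
$\mathcal L(u)=\int e^{-u\sigma}dm(\sigma)$. Choosing the sign of $b$ according to
that of $\mathcal L(\log V)$, we obtain
$\int_0^{+\infty}e^u|\mathcal L(u)|du<+\infty$. For $\Re z<1/2$,
$$\int_0^{+\infty}e^{zu}\mathcal L(u)\,du=\int\frac{dm(\sigma)}{\sigma-z},$$
and the left-hand side is holomorphic in $\Re z<1$. By the Stieltjes inversion
formula, $m$ vanishes on $[1/2,1)$. Then $e^u\mathcal L(u)=m(\{1\})$ is integrable,
so that $m=0$, a contradiction.
\end{proof}

\section{Moments of a lattice and of its dual}\label{sec:moments}

Let $(V_j)$ and $(V_j^*)$ be independent Poisson processes of intensity $1/2$ on
$(0,+\infty)$, and write $\mathbb E$ for the corresponding expectation. We set
$S(f)=2\sum_jf(V_j)-\int f$ and define $S^*(f)$ in the same way. The factor $2$
accounts for the pairs $\pm x$.

\begin{proposition}\label{prop:moments}
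Let $P$ and $D$ be disjoint sets with $K:=|P|+|D|\leq n^{1/5}(\log n)^{2/3}$. Let
$f_i\in\cF(n/5)$ for $i\in P$, all but at most two of them in $\cF(U)$, and let
$g_j\in\cF(U)$ for $j\in D$. Then
$$\left|\int_{X_n}\prod_{i\in P}S_L(f_i)\prod_{j\in D}S_{L^*}(g_j)\,d\mu_n
-\mathbb E\Big(\prod_{i\in P}S(f_i)\prod_{j\in D}S^*(g_j)\Big)\right|
\leq e^{-n/100}.$$
\end{proposition}

We call the exceptional indices \emph{long} and all the others \emph{short}. A
short function has $L^1$-norm at most $e^U$. So any product of $L^1$-norms over
distinct indices is at most
$$\Delta:=4e^{n/5+KU}=n^{o(n)}.$$
Since $KU$ may exceed any multiple of $n$, a single saving $e^{-cn}$ cannot absorb
$\Delta$. We shall therefore split the integrals into pieces, each of which pays
for itself.

Let $(\ell_i)_{i\in I}$ be integer linear forms on a free $\ZZ$-module $M$ of
finite rank, whose only common zero is $0$. An index is a \emph{coloop} if its form
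occurs in no linear relation. For the coordinate forms on $A\cap\ZZ^I$, this agrees
with the previous definition. A \emph{circuit} is a minimal dependent subfamily. It
satisfies a relation $\sum a_i\ell_i=0$ with $(a_i)$ a primitive integer vector and
all $a_i\neq0$. It is \emph{trivial} if it has one element, or if it has two
elements and $|a_1|=|a_2|=1$.

\begin{lemma}\label{lem:circuits}
Let $|I|\leq K$, let $f_i\in\cF(n/5)$ for $i\in I$, with at most two long indices,
and let
$$\cJ=\sup_{(y_i)}\int_{[M]}\prod_{i\in I}|f_i(y_i+\ell_ix)|\,dx.$$
\begin{enumerate}[a)]
\item We have $\cJ\leq\Delta$.
\item If there are at most $m$ coloops, all short, then $\cJ\leq n^Ke^{mU}$.
\item If in addition some circuit is nontrivial, then
$\cJ\leq n^Ke^{mU}e^{-n/40}$.
\item The bounds in a) and b) also hold for the density of the image of the measure
$\prod|f_i(\ell_ix)|dx$ under any nonzero integer linear form.
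\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $f_i\geq0$. For a), we keep a maximal independent family of
forms and bound the other factors by $1$. The determinant of this family is a
nonzero integer, so that $\cJ$ is at most the product of the corresponding
$\|f_i\|_1$.

Suppose now that the whole family is a circuit, with relation $a$. We claim that
$\cJ\leq n$, and that $\cJ\leq e^{-n/40}$ if the circuit is nontrivial. If $|I|=1$,
then $M=0$ and $\cJ\leq1$. Otherwise $(\ell_i)$ embeds $M$ with finite index in
$a^\perp\cap\ZZ^I$. The integral over $[a^\perp]$ is a value of the convolution of
the functions $|a_i|^{-n}f_i(\cdot/a_i)$. Hence, by Fourier inversion,
$$\cJ\leq\int_{\RR^n}\prod_{i\in I}|\hat f_i(a_i\xi)|\,d\xi.$$
\begin{itemize}
\item If $|I|=2$, this is at most $n|a_1a_2|^{-n/2}$.
\item If $3\leq|I|\leq n^{1/10}$, we take three factors, including the long ones,
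in $L^3$ and the others in $L^\infty$. Since
$\|\hat f\|_3\leq\|\hat f\|_2^{1/3}\|\hat f\|_4^{2/3}$, \eqref{eq:L4} gives
$\cJ\leq\sqrt n\,e^{-n/35}e^{n^{9/10}}$.
\item If $|I|>n^{1/10}$, we take the long factors in $L^\infty$ and the $q$ short
ones in $L^q$. By \eqref{eq:Lq}, $\cJ\leq\Delta(e/q)^{n/2}\leq n^{-n/21}$.
\end{itemize}
This proves the claim.

In general, let $I_0$ be a circuit and let $M'$ be the common kernel of its forms.
Since $M\simeq(M/M')\oplus M'$, Fubini's theorem shows that $\cJ$ is at most the
product of the analogous quantities for $(M/M',I_0)$ and for $(M',I\setminus I_0)$.
A relation among the forms restricts to a relation on $M'$, so no new coloop is
created. We repeat this until the remaining forms are independent. They are then
coloops of the original family and contribute at most $e^{mU}$. This proves b).
Starting with a nontrivial circuit proves c).

For d), it suffices to consider a primitive form $\beta$, since multiplying it by
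a nonzero integer can only lower the supremum of the density. The density is then
bounded by the quantity $\cJ$ attached to $(\ker\beta,I)$. Again no new coloop is
created.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moments}]
The cases $K\leq1$ are clear. By dominated convergence, we may assume that the
$g_j$ are smooth. The Poisson summation formula then gives
$S_{L^*}(g_j)=S_L(\hat g_j)$, and we apply \eqref{eq:centred} to the functions
$f_i$ and $\hat g_j$.

\smallskip
\noindent\emph{Step 1: the terms.} Let $\cA$ be a subspace of $\QQ^P\times\QQ^D$.
Let $A$ be its projection on $\QQ^P$ and let $A'$ be the orthogonal complement of
$\cA\cap\QQ^D$ in $\QQ^D$. For $(a,y)\in\cA$ and $a'\in A'$, put
$B(a,a')=y\cdot a'$. This defines a rational bilinear form on $A\times A'$, and
$\cA\mapsto(A,A',B)$ is a bijection onto the set of all such triples.

Let $\kappa$ be the index in $A\cap\ZZ^P$ of the projection of
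$\cA\cap\ZZ^{P\cup D}$. Then $\kappa B$ takes integer values at integer points. We
integrate first over the fibre $[\cA\cap\QQ^D]$. The integer points of
$\cA\cap\QQ^D$ and of $A'$ form lattices with the same covolume, so that Fourier
inversion turns the term indexed by $\cA$ into
\begin{equation}\label{eq:term}
\cT=\kappa^{-n}\int_{[A]}\int_{[A']}\prod_{i\in P}f_i(x_i)\prod_{j\in D}g_j(\xi_j)
\,e^{-2\pi iB(x,\xi)}\,d\xi\,dx.
\end{equation}
Here $B$ is extended by means of the scalar product of $\RR^n$. The space $\cA$ has
no loop and no coloop exactly when the following conditions hold:
\begin{itemize}
\item $A$ and $A'$ have no loop;
\item $B(\mathbf e_i,\cdot)\neq0$ for each coloop $i$ of $A$;
\item $B(\cdot,\mathbf e_j)\neq0$ for each coloop $j$ of $A'$.
\end{itemize}

We say that $A$ is \emph{diagonal} if all its circuits are trivial. Then
$A\cap\ZZ^P$ has a basis of vectors with entries $0,\pm1$, whose supports, the
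\emph{blocks}, partition $P$. The \emph{main terms} are those for which $A$ and
$A'$ are diagonal and $B=0$. They have $\kappa=1$ and no block of size one. A block
$Q\subset P$ carries $2^{|Q|-1}$ choices of signs, and
$2^{|Q|-1}\int\prod_{i\in Q}f_i$ is the joint cumulant of the $S(f_i)$, $i\in Q$.
The same holds for $D$. Hence the sum of the main terms is exactly the Poisson
moment in the statement.

\smallskip
\noindent\emph{Step 2: terms of large height.} We use the coordinates indexed by
$I(A)$ and $I(A')$. Let $(B_{ij})$ be the matrix of $B$ in these coordinates and
put
$$H=\kappa\,d(A)\,d(A')\max\big(1,\max_{i,j}|B_{ij}|\big).$$
The numbers $\kappa d(A)d(A')B_{ij}$ are integers of size at most $H$. A triple
with $H\leq H_0$ is thus determined by $I(A)\cup I(A')$, by $\kappa$, $d(A)$,
$d(A')$, and by at most $K^2$ integers in $[-H_0,H_0]$. So there are at most
$(3H_0)^{2K^2}$ such triples.

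Taking absolute values gives $|\cT|\leq(\kappa d(A)d(A'))^{-n}\Delta$. If
$B_{ij}\neq0$, we may instead fix all coordinates except $x_i$ and $\xi_j$ and
apply Plancherel's theorem in these two. This multiplies the last bound by
$n|B_{ij}|^{-n/2}$. Therefore $|\cT|\leq n\Delta H^{-n/2}$. Since $K^2=o(n)$, a
dyadic summation shows that the terms with $H>n$ contribute at most $n^{-n/3}$.

There remain at most $(3n)^{2K^2}=e^{o(n)}$ terms. It is now enough to prove that
every term other than a main term satisfies
\begin{equation}\label{eq:goal}
|\cT|\leq e^{-n/80}.
\end{equation}

\smallskip
\noindent\emph{Step 3: integrating coloops.} Let $J$ be a nonempty set of coloops
of $A$ and let $q\geq|J|$. Let $\rho$ be the measure $\prod|g_j(\xi_j)|d\xi$ on
$[A']$, and let $\cJ'$ be a bound for it given by Lemma \ref{lem:circuits} a) or
b). For $i\in J$, integration in $x_i$ produces $\hat f_i(\beta_i\xi/\kappa)$,
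where $\beta_i=\kappa B(\mathbf e_i,\cdot)$ is a nonzero integer form. By Lemma
\ref{lem:circuits} d),
$$\int|\hat f_i(\beta_i\xi/\kappa)|^q\,d\rho\leq\kappa^n\cJ'\|\hat f_i\|_q^q.$$
The mass of $\rho$ is also at most $\cJ'$. H\"older's inequality now yields
\begin{equation}\label{eq:coloops}
|\cT|\leq\cJ_J\,\cJ'\prod_{i\in J}\|\hat f_i\|_q.
\end{equation}
Here $\cJ_J$ is the quantity of Lemma \ref{lem:circuits} for the indices
$P\setminus J$ and the integer points of $\{a\in A:\ a_i=0\textrm{ for }i\in J\}$.
The same argument applies with $A$ and $A'$ exchanged.

\smallskip
\noindent\emph{Step 4: proof of \eqref{eq:goal}.} Suppose that $A$ or $A'$ has more
than $n^{1/10}$ coloops. We take for $J$ its short coloops, and $q=|J|$. Then
\eqref{eq:coloops}, \eqref{eq:Lq} and Lemma \ref{lem:circuits} a) give
$|\cT|\leq\Delta^3(e/q)^{n/2}\leq n^{-n/21}$.

So we may assume that both have at most $n^{1/10}$ coloops. The bound in Lemma
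\ref{lem:circuits} b) is then $n^Ke^{n^{9/10}}=e^{o(n)}$. Three cases remain.
\begin{itemize}
\item[$\diamond$] $A$ has a long coloop. We take for $J$ the long coloops, and
$q=4$. By \eqref{eq:coloops} and \eqref{eq:L4}, $|\cT|\leq e^{o(n)}e^{-n/70}$.
\item[$\diamond$] $A$ has no long coloop, and $A$ or $A'$ is not diagonal. We take
absolute values in \eqref{eq:term}. By Lemma \ref{lem:circuits} b) and c),
$|\cT|\leq e^{o(n)}e^{-n/40}$.
\item[$\diamond$] $A$ has no long coloop, $A$ and $A'$ are diagonal, and $B\neq0$.
Choose a block $Q$ of $A$ whose basis vector $a$ satisfies $B(a,\cdot)\neq0$. The
variable of this block occurs only in the phase and in the function
$\prod_{i\in Q}f_i\in\cF(n/5)$. We may therefore treat $Q$ as a single coloop in
Step 3. With $q=4$ we get $|\cT|\leq e^{o(n)}e^{-n/70}$.
\end{itemize}
This proves \eqref{eq:goal} and the proposition.
\end{proof}

\section{A change of measure}\label{sec:measure}

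In this section we fix $\omega\geq1$, $V_0\geq16\omega^2$, and two functions
$b,b^*$ as in Lemma \ref{lem:density}. The letter $C_1$ denotes constants depending
on these data, and $n$ is large in terms of them. The density that we want for the
volumes $V(x)$, $x\in L$, is
$$\lambda(V)=\begin{cases}
1/(10V_0)&\textrm{if }V\leq V_0,\\
1+b(V)-\omega V^{-1/2}\big(1+\log(V/V_0)\big)^{-3/8}\one_{V\leq e^U}
&\textrm{if }V>V_0.
\end{cases}$$
We define $\lambda^*$ in the same way from $b^*$. These functions are equal to $1$
for $V>e^U$, and lie in $[1/4,3/2]$ for $V>V_0$. We set
$$\tilde S_L(h)=S_L(h)-\int h(\lambda-1),\qquad
\tilde S_{L^*}(h)=S_{L^*}(h)-\int h(\lambda^*-1).$$

\begin{proposition}\label{prop:measure}
There is a probability measure $\mathbf P$ on $X_n$, with expectation $\mathbf E$,
such that:
\begin{enumerate}[a)]
\item $\|d\mathbf P/d\mu_n\|_{L^2(\mu_n)}\leq\exp(C_1n^{1/5})$;
\item the probability that some $x\in L\setminus\{0\}$ has $V(x)\leq V_0$ is at
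most $1/10$;
\item $\mathbf E|\tilde S_L(h)|\leq2\|h\|_2+n^{-10}$ for all $h\in\cF(n/5)$;
\item b) and c) also hold for $L^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\phi=\frac14\log\lambda$ and $\phi^*=\frac14\log\lambda^*$. Then $\phi/C_1$
and $\phi^*/C_1$ belong to $\cF(U)$, and
$$\|\phi\|_2^2+\|\phi^*\|_2^2\leq C_1+C_1\int_0^U(1+u)^{-3/4}du\leq C_1n^{1/5}.$$

We first work with the Poisson processes. Let $\Sigma=S(\phi)+S^*(\phi^*)$. The
exponential formula
$\log\mathbb Ee^{tS(\phi)}=\frac12\int(e^{2t\phi}-1-2t\phi)$ shows that
\begin{equation}\label{eq:expmoment}
\mathbb Ee^{2\Sigma}\geq1,\qquad\mathbb Ee^{8|\Sigma|}\leq\exp(C_1n^{1/5}).
\end{equation}
It also shows that, under the weight $e^{2\Sigma}/\mathbb Ee^{2\Sigma}$, the two
processes are Poisson with intensities $\lambda/2$ and $\lambda^*/2$. Under this
weight, $S(h)$ has mean $\int h(\lambda-1)$ and variance
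$2\int h^2\lambda\leq3\|h\|_2^2$.

Let $k=\lfloor n^{1/5}\sqrt{\log n}\rfloor$ and $T(x)=\sum_{j<k}x^j/j!$. For real
$x$ we have $|T(x)|\leq e^{|x|}$ and
$|e^x-T(x)|\leq|x|^ke^{|x|}/k!\leq2^{-k}e^{3|x|}$. Hence
\begin{equation}\label{eq:taylor}
|T(x)^2-e^{2x}|\leq2^{1-k}e^{4|x|}.
\end{equation}
We put
$$W(L)=T\big(S_L(\phi)+S_{L^*}(\phi^*)\big)^2,\qquad
d\mathbf P=\frac{W\,d\mu_n}{\int W\,d\mu_n}.$$

Let $h\in\cF(n/5)$ and let $\Phi$ be a polynomial of degree at most $2$ with
coefficients bounded by $n^2$. We expand $W\Phi(S_L(h))$ into monomials in
$S_L(\phi/C_1)$, $S_{L^*}(\phi^*/C_1)$ and $S_L(h)$. They have degree at most $2k$,
with at most two long factors. The absolute values of the coefficients add up to at
most $3n^2e^{4C_1}$. So Proposition \ref{prop:moments} applies. Moreover
$\mathbb ES(h)^4\leq Cn^2$ and $k/n^{1/5}\to+\infty$. Using \eqref{eq:expmoment},
\eqref{eq:taylor} and the Cauchy--Schwarz inequality, we obtain
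\begin{equation}\label{eq:transfer}
\int W\Phi(S_L(h))\,d\mu_n=\mathbb E\big(e^{2\Sigma}\Phi(S(h))\big)+O(2^{-k/2}).
\end{equation}
In particular $\int W\,d\mu_n\geq1/2$. Proposition \ref{prop:moments} also applies
to $W^2$, which has degree less than $4k$, and gives
$\int W^2d\mu_n\leq\mathbb Ee^{4|\Sigma|}+1$. This proves a).

Next, $|\int h(\lambda-1)|\leq C_1U^{5/8}=C_1\sqrt n$. We may thus take
$\Phi(x)=(x-\int h(\lambda-1))^2$ in \eqref{eq:transfer}. We find that
$\mathbf E\tilde S_L(h)^2\leq3\|h\|_2^2+O(2^{-k/3})$, which implies c). With
$h=V_0^{-1/2}\one_{V\leq V_0}$ and $\Phi$ affine, we find that the expected number
of nonzero vectors with $V\leq V_0$ is $1/10+o(1)$. These vectors come in pairs,
whence b). Finally, d) follows on exchanging $L$ and $L^*$.
\end{proof}

\section{Proof of Theorem \ref{thm:universal}}\label{sec:proof}

We keep the notation of the previous section. The thinning in $\lambda$ lowers
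$\int V^{-\sigma}(\lambda-1)dV$ by $\omega V_0^{-\veps}p(\veps)$, where
$$p(\veps)=\int_0^{U-\log V_0}(1+u)^{-3/8}e^{-\veps u}du.$$
This function is decreasing and satisfies
\begin{equation}\label{eq:push}
c\min(U,1/\veps)^{5/8}\leq p(\veps)\leq1/\veps,\qquad
V_0^{-\veps}p(\veps)\geq p(0)e^{-\veps U}.
\end{equation}
We compare it with the fluctuating part of $Z(L,\sigma)$, normalized as
$$Y(\veps)=V_0^\veps\Big(\tilde S_L(h_\sigma\one_{V>V_0})
+\tilde S_{L^*}(h^*_\sigma\one_{V>V_0})\Big).$$

\begin{lemma}\label{lem:noise}
There is an absolute constant $C_0\geq1$ such that, for $n$ large in terms of
$\omega,V_0,b,b^*$,
$$\mathbf E\Big(\sup_{0\leq\veps\leq1/2}|Y(\veps)|/p(\veps)\Big)\leq C_0.$$
\end{lemma}

\begin{proof}
The derivative $Y'(\veps)$ is obtained by differentiating the functions
$V_0^\veps h_\sigma$ and $V_0^\veps h^*_\sigma$. We split them at $V=e^{n/5}$. On
the range $V>e^{n/5}$ we have $\tilde S=S$. By \eqref{eq:variance}, Lemma
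\ref{lem:weights} d) and Proposition \ref{prop:measure} a), this range contributes
at most $C_1\exp(C_1n^{1/5}-cn)=o(1)$ to $\mathbf E|Y(\veps)|$ and to
$\mathbf E|Y'(\veps)|$.

On $V_0<V\leq e^{n/5}$ we write
$$V_0^\veps h_\sigma=V^{-1/2}(V/V_0)^{-\veps}-V_0^\veps w_\sigma.$$
Let $\ell=\min(n,1/\veps)$. The derivative of the first term has squared $L^2$-norm
at most $\int_0^nu^2e^{-2\veps u}du\leq\ell^3$. By Lemma \ref{lem:weights} b), the
derivatives of $V_0^\veps w_\sigma$ and of $V_0^\veps h^*_\sigma$ are bounded by
$Cne^{-n\veps/8}V^{-1/2}$. So their $L^2$-norms are at most
$Cn^{3/2}e^{-n\veps/8}\leq C\ell^{3/2}$. All these derivatives belong to $\cF(n/5)$
after division by $n^2$. Proposition \ref{prop:measure} c) and d) therefore give
$$\mathbf E|Y'(\veps)|\leq C\min(n,1/\veps)^{3/2}.$$
In the same way, $\mathbf E|Y(1/2)|\leq C$.

Since $p$ is decreasing,
$$\sup_\veps\frac{|Y(\veps)|}{p(\veps)}\leq\frac{|Y(1/2)|}{p(1/2)}
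+\int_0^{1/2}\frac{|Y'(\veps)|}{p(\veps)}d\veps.$$
Now $U^{5/8}=\sqrt n$, so that $1/p(\veps)\leq C(n^{-1/2}+\veps^{5/8})$ by
\eqref{eq:push}. The expectation of the right-hand side is thus at most
$$C+\frac C{\sqrt n}\int_0^{+\infty}\min(n,1/\veps)^{3/2}d\veps
+C\int_0^{1/2}\veps^{-7/8}d\veps,$$
which is bounded by an absolute constant.
\end{proof}

We can now choose the parameters. We take $\omega=20C_0$, and then
$V_0\geq16\omega^2$ so large that $2\omega V_0^{-\delta}/\delta<\delta/4$. The
function $(V_0^{1-\sigma}-1)/(1-\sigma)$ extends continuously to $[1/2,1]$. By
Lemma \ref{lem:density}, we may choose $b$ such that
\begin{equation}\label{eq:target}
\left|\int_{V_0}^{+\infty}b(V)V^{-\sigma}dV-\frac{V_0^{1-\sigma}-1}{1-\sigma}
-F(\sigma)\right|<\frac\delta4\qquad(1/2\leq\sigma<1).
\end{equation}
We choose $b^*$ in the same way from $F^*$, and we let $n$ be large.

Let $G$ be the set of those $L\in X_n$ such that:
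\begin{itemize}
\item neither $L$ nor $L^*$ has a nonzero vector with $V\leq V_0$;
\item $|Y(\veps)|\leq\omega p(\veps)/2$ for all $\veps\in[0,1/2]$;
\item the same bound holds with the roles of $L$ and $L^*$ exchanged.
\end{itemize}
By Proposition \ref{prop:measure}, Lemma \ref{lem:noise} and Markov's inequality,
$\mathbf P(G)\geq3/5$. Proposition \ref{prop:measure} a) and the Cauchy--Schwarz
inequality then give $\mu_n(G)\geq\exp(-C_1n^{1/5})$.

Let $L\in G$ and $\sigma\in[1/2,1)$. By Lemma \ref{lem:weights} a),
$$Z(L,\sigma)=-\int_0^{V_0}h_\sigma+\int_{V_0}^{e^U}h_\sigma(\lambda-1)
+V_0^{-\veps}Y(\veps)+R(\sigma),$$
where
$$R(\sigma)=-\int_0^{V_0}h^*_\sigma+\int_{V_0}^{e^U}h^*_\sigma(\lambda^*-1).$$
By Lemma \ref{lem:weights} c), replacing $h_\sigma$ with $V^{-\sigma}$ in the first
two integrals costs at most $2e^{U/2-cn}=o(1)$. Using \eqref{eq:target}, we get
\begin{equation}\label{eq:final}
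Z(L,\sigma)+\frac1{1-\sigma}-F(\sigma)
=\eta(\sigma)-V_0^{-\veps}\big(\omega p(\veps)-Y(\veps)\big)+R(\sigma),
\end{equation}
with $|\eta(\sigma)|\leq\delta/2$. For $V>V_0$ we have $\lambda^*-1\leq b^*$ and
$|\lambda^*-1|\leq1$. So Lemma \ref{lem:weights} b) yields
$$R(\sigma)\leq C_1e^{-n\veps/7},\qquad|R(\sigma)|\leq2e^{U/2}e^{-n\veps/7}.$$

By \eqref{eq:push}, the right-hand side of \eqref{eq:final} is at most
$$\frac\delta2-\frac\omega2p(0)e^{-\veps U}+C_1e^{-n\veps/7}.$$
Since $p(0)\geq c\sqrt n$ and $U\leq n/7$, this is at most $\delta/2$, which proves
(i). If $\veps\geq\delta$, the same right-hand side is at least
$$-\frac\delta2-\frac{3\omega V_0^{-\delta}}{2\delta}-2e^{U/2-n\delta/7}>-\delta,$$
which proves (ii). The definition of $G$ is symmetric in $L$ and $L^*$, so that
(iii) holds as well. \qed

\section{Applications}\label{sec:applications}

By the functional equation, $Z(L,\sigma)$ and $Z(L^*,1-\sigma)$ have the same sign
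for $0<\sigma<1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Theorem \ref{thm:universal} with $F=F^*=0$ and $\delta=1/4$. On $[1/2,1)$,
both $Z(L,\cdot)$ and $Z(L^*,\cdot)$ are then smaller than $1/4-2$. Hence
$Z(L,\cdot)<0$ on $(0,1)$, that is, $E_n(L,\cdot)<0$ on $(0,n/2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zeros}]
Approximating $A$ and decreasing $\delta$, we may assume that $A$ is finite, that
$\delta<1/2$, and that $A$ is at distance more than $2\delta$ from $\{0,1/2,1\}$.
Choose a continuous $F$ which vanishes outside the $\delta$-neighbourhood of $A$
and satisfies $F(a)=1+1/(1-a)$ for $a\in A\cap(1/2,1)$. Define $F^*$ in the same
way from $1-A$. For the lattices given by Theorem \ref{thm:universal},
$Z(L,\cdot)$ is positive on $A$ and negative outside its $\delta$-neighbourhood. We
conclude by the intermediate value theorem.
\end{proof}

The lower bound in Theorem \ref{thm:main} is unlikely to be sharp. Near the central
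point, the fluctuations of $Z$ resemble those of a random polynomial near $1$, and
the probability that such a polynomial has no real zero decays like a power of its
degree \cite{DPSZ}. This analogy is only heuristic, but it suggests the following.

\begin{question}
Is the measure in Theorem \ref{thm:main} equal to $n^{-\theta+o(1)}$ for some
$\theta>0$?
\end{question}

We have only modified the density of the vectors with $V\leq e^{U}$. A stronger
property, which implies the absence of real zeros, seems to require acting at all
scales.

\begin{question}
For all large $n$, is there $L\in X_n$ such that
$\sum_{x\in L}e^{-\pi t|x|^2}<1+t^{-n/2}$ for every $t>0$?
\end{question}

\end{document}
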